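# Fluctuation exponents of a 1+1 dimensional directed polymer with power-law tail at fixed temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a $(1+1)$-dimensional directed polymer with Gaussian steps. At each integer time its sites form a Poisson process, and they carry i.i.d. weights with a regularly varying right tail of index $\alpha>2$. At every fixed temperature, we prove that the log-partition function fluctuates on the scale $N^{\chi+o(1)}$ and that the path wanders on the scale $N^{\zeta+o(1)}$, where
$$\chi=\max\Big\{\frac13,\frac3{2\alpha-1}\Big\},\qquad \zeta=\max\Big\{\frac23,\frac{\alpha+1}{2\alpha-1}\Big\}.$$
For this model, this confirms the exponents predicted by Zhang, Krug and Biroli–Bouchaud–Potters in the whole range $\alpha>2$, including the transition to the KPZ exponents at $\alpha=5$. The proof uses no exact solvability. It rests on a covariance identity for two polymers in the same environment, a count of the places where a large weight can force them to merge, and an induction on the time scale.

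## 1 Introduction

### 1.1 Setup of the model

Let $\Pi_t$, $t\in\mathbb Z$, be independent Poisson processes of unit intensity on $\mathbb R$. A *point* is an element of $\mathbb Z\times\mathbb R$, and a *site* of row $t$ is a point $(t,y)$ with $y\in\Pi_t$. The sites carry i.i.d. real random variables $\xi(t,y)$. We denote this environment by $\omega$, its law by $\mathbb Q$, and the corresponding expectation and norms by $\mathbb E$ and $\|\cdot\|_q$.

Put $\rho_n(x)=(2\pi n)^{-1/2}e^{-x^2/2n}$. A path from $(s,x)$ to $(t,y)$ is a sequence $S$ with $S_s=x$, $S_t=y$ and $S_i\in\Pi_i$ for $s<i<t$. The partition function at inverse temperature $\beta>0$ is
$$Z(s,x;t,y)=\sum_S\ \prod_{i=s+1}^t\rho_1(S_i-S_{i-1})\,\exp\Big\{\beta\sum_{s<i<t}\xi(i,S_i)\Big\}.\tag{1.1}$$
We write $Z_N=Z(0,0;N,0)$. The polymer measure $\mathbb P^\omega_{N,\beta}$, with expectation $\mathbb E^\omega_{N,\beta}$, is obtained by dividing the terms of $Z_N$ by their sum. A zero-temperature model on the same set of sites appears in [CFNY15]. As in [BCK14, BL19], working in continuous space makes the law of the model invariant under shears.

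The basic problem is to find the exponents $\chi$ and $\zeta$ for which $\log Z_N$ fluctuates like $N^\chi$ and the path like $N^\zeta$. For light tails one expects the KPZ values $1/3$ and $2/3$, which are known for solvable models [BQS11, Se12]. For tails of index $\alpha$, the largest weight within reach of the path has size $N^{(1+\zeta)/\alpha}$, and reaching it costs $N^{2\zeta-1}$. Balancing the two gives $\zeta=(\alpha+1)/(2\alpha-1)$, which exceeds $2/3$ exactly when $\alpha<5$. This prediction goes back to Zhang [Zh90] and Krug [Kr91], and was formulated for polymers by Biroli, Bouchaud and Potters [BBP07].

For $\alpha<2$ a few weights dominate, and scaling limits were found by Hambly and Martin [HM07], Auffinger and Louidor [AL11], and Berger and Torri [BT19]. The growth rate of last passage values at $\alpha=2$ was determined in [GGN24, BSV26]. For $\alpha>2$, Dey and Zygouras [DZ16] treated the regime in which $\beta=\beta_N$ vanishes so fast that the path remains diffusive. Cao and Rang [CR26], whose paper is the starting point of this one, extended that analysis to spatially correlated environments. They use the balance above to locate their critical moment. The fixed-temperature problem behind these works is described as open in [BT19, Section 2.5] and [GGN24].

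We make one assumption.

**(A)** $\mathbb Q(\xi>x)=x^{-\alpha}L(x)$ for $x>0$, where $\alpha\in(2,\infty)$ and $L$ is slowly varying.

Nothing is required of the left tail. Set
$$\chi=\begin{cases}\dfrac3{2\alpha-1},&2<\alpha\le5,\\[2mm] \dfrac13,&\alpha\ge5,\end{cases}\qquad\qquad \zeta=\frac{1+\chi}2 .$$

**Theorem 1.1.** *Assume (A) and fix $\beta>0$. Then $Z_N$ is almost surely finite, and for every $1\le q<\alpha-\frac12$,*
$$\lim_{N\to\infty}\frac{\log\|\log Z_N-\mathbb E\log Z_N\|_q}{\log N}=\chi .$$
*In particular, $\operatorname{Var}(\log Z_N)=N^{2\chi+o(1)}$ when $\alpha>5/2$.*

**Theorem 1.2.** *Assume (A) and fix $\beta>0$. For every $1\le q<2\alpha-1$,*
$$\lim_{N\to\infty}\frac{\log\mathbb E\,\mathbb E^\omega_{N,\beta}\big[\max_{t\le N}|S_t|^q\big]}{q\log N}=\zeta .$$

**Remark 1.3.** For $\alpha>7/2$ we have $\chi<1/2$, so the fluctuations are polynomially smaller than the scale $\sqrt N$ given by the usual concentration inequalities. The theorems identify exponents and say nothing about limit laws. The proof uses shear invariance and independence of the weights. It does not cover the simple random walk on $\mathbb Z$ or the long-range kernels of [CR26].

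### 1.2 Strategy of the proof

Call $v_u=\beta\xi(u)$ the *weight* of the site $u$. Let $\nu$ be its law and $\bar\nu(s)=\nu((s,\infty))$. Fix $K\ge1$ with $\nu([-K,K])\ge1/2$, and call a site *ordinary* if $|v_u|\le K$. For $W\ge K$, let $Z^W$ be the partition function after deleting all sites of weight larger than $W$. Put
$$F^W(s,x;t,y)=\log\frac{Z^W(s,x;t,y)}{\rho_{t-s}(y-x)},\qquad F_n^W=F^W(0,0;n,0),\qquad c_n^W=\mathbb EF_n^W .$$
We ask for how long the fluctuations remain comparable to the truncation level. For $0\le z\le3$, consider the following statement.

**$(\mathrm H_z)$** For all $k\ge1$ and $\varepsilon>0$ there is $C$ such that $\|F_n^W-c_n^W\|_k\le CW^{1+\varepsilon}$ whenever $W\ge K$ and $1\le n\le W^z$.

Since $F_1^W=0$, the statement $(\mathrm H_0)$ is trivial. We prove $(\mathrm H_z)$ for all
$$z<z_\alpha:=1/\chi=\min\{3,(2\alpha-1)/3\}.$$
There are three steps.

First, the derivative in $x$ of $\mathbb E[(F^W(0,x;n,0)-F_n^W)^2]$ is a sum of nonnegative terms, which we call the *flux*. Only the places where the polymers from $0$ and $x$ are about to merge contribute to it. This is a Poisson counterpart of the Gaussian integration by parts of Gu and Quastel [GQ24], who also use the exchangeability of two polymers after they meet. Related covariance–coalescence identities for solvable models are in [RSZZ26, GQX26].

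Second, we bound the flux due to weights of size $w$. A new site of weight somewhat larger than $w$, inserted where the polymers are about to merge, becomes their first common bottleneck. There is only one first bottleneck, so the set of such places has expected area at most about $w^\alpha$. Under $(\mathrm H_z)$ this set has width about $w^{(1+z)/2}$, which limits its duration. The resulting bound on the flux is $w^{(3-z)/2}$.

Third, when $z<z_\alpha$ this bound shows that fluctuations at time $W^z$ are polynomially smaller than $W$ with high probability. Concatenating independent blocks then gives $(\mathrm H_{z+\delta})$. Bootstrapping tail bounds through independent blocks is in the spirit of [GH23].

The lower bounds come from a single large weight when $\alpha\le5$, and from a lower bound on the flux when $\alpha>5$.

### 1.3 Organization of the paper

Section 2 collects estimates for the truncated model and compares it with the original one. Section 3 proves the covariance identity and bounds the flux. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. An elementary lemma is proved in Appendix A.

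Throughout, $\varepsilon>0$ is small and fixed, $W$ is large depending on $\varepsilon$ and $z$, and
$$\Lambda=W^\varepsilon,\qquad B=W^4 .$$
An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(W^{-k})$ for every $k$, uniformly in the remaining parameters. Constants $C$ may depend on $\nu,z,\varepsilon$. Exponents written $C_\alpha$ depend only on $\alpha$. Both may change from line to line. By (A),
$$\Lambda^{-1}s^{-\alpha}\le\bar\nu(s)\le\Lambda s^{-\alpha}\quad(1\le s\le2W),\qquad \nu((s,W])\ge\tfrac12\bar\nu(s)\quad(s\le W/2).\tag{1.2}$$
Sets of points are measured by the product of counting and Lebesgue measure, written $|\cdot|$ or $dp$. Within a row we identify a site with its position.

We use the Mecke formula [LP17, Theorems 4.1 and 4.4]. For a Poisson process $\mathcal P$ with $\sigma$-finite intensity $\mathsf m$, and for $f$ nonnegative or absolutely integrable,
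$$\mathbb E\sum_{u\in\mathcal P}f(u,\mathcal P)=\int\mathbb Ef(u,\mathcal P+\delta_u)\,\mathsf m(du).$$
The same formula holds for ordered pairs of distinct points, with two points added.

## 2 The truncated model and its comparison with the original one

### 2.1 Symmetry, convexity and ordering

Call $\phi:\mathbb R\to[0,\infty)$ *admissible* if $\phi\equiv0$, or if $\phi>0$ and $\log\phi(y)+y^2$ is convex. Let $\mu$ be the truncated polymer measure from $(0,0)$ to $(n,0)$.

**Lemma 2.1.** *Let $W\ge K$.*

*(a) The law $\mathbb Q$ is invariant under time shifts, time reversal and deterministic translations of the individual rows. For all $a,b\in\mathbb R$, the field $F^W(s,x+a+bs;t,y+a+bt)$ has the same law as $F^W(s,x;t,y)$.*

*(b) Almost surely $F^W(s,x;t,y)$ is finite and smooth in $(x,y)$. For every $c\in\mathbb R$,*
$$|F^W(s,x;t,y)-c|\le C+C\max|F^W(s,x';t,y')-c|,$$
*where the maximum is over integers with $|x'-x|,|y'-y|\le3$. The same holds in either variable with the other one fixed.*

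*(c) The function $y\mapsto Z^W(s,x;t,y)Z^W(t,y;s',x')$ is admissible. It remains so if the intermediate sites of the paths in either factor are restricted in a way that does not depend on $y$. Every admissible $\phi$ satisfies $\phi(y)\le e\int_{y-1}^{y+1}\phi$. If row $t$ has ordinary sites in both $[y-d,y]$ and $[y,y+d]$, it also satisfies*
$$\phi(y)\le e^{d^2+K}\sum_{u\text{ ordinary in row }t}e^{v_u}\phi(u).\tag{2.1}$$

*(d) For $x_1<x_2$, the ratio $Z^W(s,x_2;t,y)/Z^W(s,x_1;t,y)$ is nondecreasing in $y$.*

*(e) We have $\mathbb E\exp F_n^W\le e^{nW}$, and $\|F_n^W\|_k\le C_knW$ for all $k$.*

*(f) For $\theta\in\mathbb R$ and $0<t<n$, there is a variable $\tilde F$ with the law of $F_n^W$ such that*
$$\log\mu(e^{\theta S_t})\le\theta^2n/8+\tilde F-F_n^W .$$

The proof is in Appendix A. By (e), (f) and Jensen's inequality,
$$\|\mu(|S_t|)\|_k\le C_knW.\tag{2.2}$$

### 2.2 Confinement and detours

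**Lemma 2.2.** *If $n\le W^3$, then w.o.p. $\mu(\max_t|S_t|>B)\le1/2$. If $(\mathrm H_z)$ holds and $n\le W^z$, then w.o.p.*
$$\mu\big(\max_t|S_t|>\Lambda\sqrt{nW}\big)\le e^{-\Lambda W}.\tag{2.3}$$

*Proof.* Lemma 2.1(f) with $\theta=\pm R/n$ gives
$$\mu(\pm S_t>R)\le\exp\{-7R^2/(8n)+\tilde F-F_n^W\}.$$
For $R=B$ we have $R^2/n\ge W^5$, while $|\tilde F-F_n^W|\le W^{9/2}$ w.o.p. by Lemma 2.1(e). For $R=\Lambda\sqrt{nW}$ we have $R^2/n=\Lambda^2W$, while $|\tilde F-F_n^W|\le\Lambda W$ w.o.p. by $(\mathrm H_z)$. Sum over $t$ and the two signs. ∎

We use two further events. The second depends on a level $w\in[K,W]$.

**(G1)** In each row $0\le t\le W^3$, every subinterval of $[-3B,3B]$ of length $\Lambda^{1/4}$ contains an ordinary site, and every subinterval of length $1$ contains at most $\Lambda$ sites.

**(G2)$_w$** We have $|F^w(s,x;t,y)-c^w_{t-s}|\le\Lambda w$ whenever $0\le s<t\le W^3$, $t-s\le w^z$ and $|x|,|y|\le2B$.

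The event (G1) holds w.o.p. by Poisson tail bounds. On it, the box $[0,W^3]\times[-3B,3B]$ contains at most $W^8$ sites, and (2.1) gives
$$\phi(y)\le e^{\Lambda}\sum_{u\text{ ordinary in row }t}e^{v_u}\phi(u)\qquad(\phi\text{ admissible},\ |y|\le2B).\tag{2.4}$$
Under $(\mathrm H_z)$, the event (G2)$_w$ also holds w.o.p. Indeed, Markov's inequality gives the bound $\Lambda^{1/2}w$ w.o.p. at the polynomially many integer endpoints, and Lemma 2.1(b) extends it to the others.

For $p=(t,y)$ and $p''=(t+\tau,y'')$ with $\tau\ge4$, define the parallelogram
$$\mathcal D(p,p'')=\Big\{(t+s,y'):\ \tfrac\tau4\le s\le\tfrac{3\tau}4,\ \big|y'-y-\tfrac s\tau(y''-y)\big|\le\sqrt{w\tau}\Big\}.$$
Its measure is at least $\frac12\tau\sqrt{w\tau}$. Let $Z_B^w$ denote $Z^w$ restricted to paths that stay in $[-B,B]$.

**Lemma 2.3.** *Suppose that (G1) and (G2)$_w$ hold, that $p,p''\in[0,W^3]\times[-B,B]$, and that $4\le\tau\le w^z$. Then for every $p'\in\mathcal D(p,p'')$,*
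$$Z^w(p;p')\,Z^w(p';p'')\ge e^{-\Lambda^2w}Z^w_B(p;p'').$$

*Proof.* Let $p'=(t+s,y')$, let $M=\max_a\rho_s(a-y)\rho_{\tau-s}(y''-a)$, and put $c=c_s^w+c_{\tau-s}^w$. Decomposing according to the site in row $t+s$ gives
$$Z_B^w(p;p'')\le W^8Me^{c+2\Lambda w+w}.$$
The function maximized in $M$ is proportional to a Gaussian density of variance $s(\tau-s)/\tau\ge3\tau/16$. Its value at $y'$ is therefore at least $Me^{-3w}$. Hence $Z^w(p;p')Z^w(p';p'')\ge Me^{c-2\Lambda w-3w}$, and the claim follows. ∎

### 2.3 Removing the truncation

Write $Z_N^W=Z^W(0,0;N,0)$. As in [DZ16, CR26], we decompose the paths according to their range.

**Proposition 2.4.** *Assume $(\mathrm H_z)$ and $N\le W^z$. Outside an event of probability at most $CN^{3/2}W^{1/2-\alpha+2\varepsilon}$,*
$$0\le\log Z_N-\log Z_N^W\le1,\qquad \mathbb P^\omega_{N,\beta}\big(\max_t|S_t|>\Lambda\sqrt{NW}\big)\le Ce^{-W}.$$

*Proof.* Let $W_k=2^kW$ and $R_k=W_k^\varepsilon\sqrt{NW_k}$. We require, for every $k\ge0$, that (2.3) holds at level $W_k$ and that $[1,N-1]\times[-R_{k+1},R_{k+1}]$ contains no site of weight larger than $W_k$. This fails with probability at most
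$$\sum_k\big(CW_k^{-\alpha}+2NR_{k+1}\bar\nu(W_k)\big)\le CN^{3/2}W^{1/2-\alpha+2\varepsilon}.$$
Let $Y_k$ be the contribution to $Z_N$ of the paths with $\max|S_t|\le R_k$. On our event,
$$Y_k\le Y_{k+1}\le Z_N^{W_k}\le(1-e^{-W_k})^{-1}Y_k .$$
Thus $Y_0\le Z_N^W\le Z_N=\lim_kY_k\le(1+Ce^{-W})Y_0$, which gives both claims. ∎

## 3 Spatial increments of the truncated log-partition function

In this section all sites of weight larger than $W$ have been deleted.

### 3.1 A covariance identity

Fix $n\ge2$ and $x>0$, and put $x_1=0$, $x_2=x$. For $i=1,2$, let $Z_i$, $F_i$ and $\mu_i$ be the values of $Z^W$ and $F^W$ and the polymer measure from $(0,x_i)$ to $(n,0)$. For a point $p=(t,y)$ with $0<t<n$, set
$$Z_i^-(p)=Z^W(0,x_i;p),\qquad Z^+(p)=Z^W(p;n,0),\qquad m_i(p)=\frac{Z_i^-(p)Z^+(p)}{Z_i}.$$
Neither $Z_i^-(p)$ nor $Z^+(p)$ depends on row $t$. The $i$th polymer visits a site $u$ with probability $\mu_i(u)=e^{v_u}m_i(u)$. If a site of weight $v$ is added at $p$, then $Z_i$ is multiplied by $1+e^vm_i(p)$, and the new site is visited with probability
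$$\pi_i^v(p)=\frac{e^vm_i(p)}{1+e^vm_i(p)}.$$
Put
$$g_i=-\log m_i,\qquad g=\max(g_1,g_2),\qquad \Delta_t(y)=\log\frac{m_2(t,y)}{m_1(t,y)},\qquad \lambda_t=\Big(\max_i\sup_y\log m_i(t,y)\Big)_+ .$$
By Lemma 2.1(d), $\Delta_t'\ge0$. Moreover $\Delta_t'$ does not depend on row $t$. Define the flux by
$$I_t(v)=\int_{-\infty}^vds\int_{\mathbb R}\pi_1^s\pi_2^s(t,y)\,\Delta_t'(y)\,dy,\qquad J_t=\int_{(-\infty,W]}\mathbb EI_t(v)\,\nu(dv),\qquad J=\sum_{t=1}^{n-1}J_t .$$
The definitions and the bound $\pi_1^s\pi_2^s\le\min_i\pi_i^s$ give
$$g\ge|\Delta_t|-\lambda_t,\qquad \int_{-\infty}^v\pi_1^s\pi_2^s\,ds\le\log(1+e^{v-g}).\tag{3.1}$$
Changing variables from $y$ to $\Delta_t(y)$, we obtain
$$I_t(v)\le C(1+v_++\lambda_t)^2.\tag{3.2}$$

**Lemma 3.1.** *Almost surely $m_i(t,y)\to0$ as $|y|\to\infty$, and $\mathbb Q(\lambda_t>d^2+K+1)\le4e^{-d/2}$ for $d>0$. If $(\mathrm H_z)$ holds, $n\le W^z$ and $x\le W^3$, then w.o.p.*
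$$\lambda_t\le\Lambda\quad\text{and}\quad m_i(t,y)\le e^{B/2-|y|}\qquad\text{for all }i,t,y.\tag{3.3}$$

*Proof.* Let $\phi=Z_i^-Z^+(t,\cdot)$. Both $\phi$ and $\phi e^{|y|}$ are admissible, and they are integrable by Lemma 2.1(a),(e). They therefore tend to zero by Lemma 2.1(c).

Condition on all rows except $t$, and choose $y^*$ with $\phi(y^*)\ge e^{-1}\sup\phi$. With probability at least $1-2e^{-d/2}$ there are ordinary sites within distance $d$ on both sides of $y^*$. Then (2.1) gives $\sup\phi\le e^{d^2+K+1}Z_i$, which proves the bound on $\lambda_t$.

The same argument for $\phi e^{|y|}$ gives $\sup_ym_ie^{|y|}\le e^\Lambda\mu_i(e^{|S_t|})$ w.o.p. By Lemma 2.1(a),(f) and $(\mathrm H_z)$, w.o.p. $\log\mu_i(e^{|S_t|})\le x+n+\Lambda W+1\le B/4$. ∎

Let $V(x)=\mathbb E[(F_2-F_1)^2]$ and $\Gamma=\mu_2(S_{n-1})-\mu_1(S_{n-1})$. Since $\Delta_{n-1}$ is nondecreasing, $\Gamma\ge0$.

**Proposition 3.2.** *The function $V$ is locally absolutely continuous, $V(0)=0$, and*
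$$V'(x)=2\sum_{t=1}^{n-1}\Big(1-\frac tn\Big)J_t\qquad\text{for a.e. }x>0.\tag{3.4}$$
*Moreover,*
$$\mathbb E\Gamma=\frac xn,\qquad \sum_{t=1}^{n-1}\frac tnJ_t=-\operatorname{Cov}(F_1,\Gamma).\tag{3.5}$$

*Proof.* Differentiating the two Gaussian factors adjacent to row $t$ shows that
$$\kappa_t^i:=\mu_i(S_{t-1}-2S_t+S_{t+1})=\sum_{u\text{ in row }t}e^{v_u}\,\partial_ym_i(u).$$
By (2.2) and Lemma 2.1(a),(e), the expectations below converge absolutely, locally uniformly in $x$. Put $\ell_i(v,y)=\log(1+e^vm_i(t,y))$. The Mecke formula gives
$$\mathbb E[F_j\kappa_t^i]=\int_{(-\infty,W]}\nu(dv)\,\mathbb E\int(F_j+\ell_j)\,\partial_y\ell_i\,dy .$$
Since $\ell_i$ vanishes at $y=\pm\infty$, the term $F_j\partial_y\ell_i$ integrates to zero. So does $\ell_j\partial_y\ell_i$ when $i=j$. In the same way, $\mathbb E\kappa_t^i=0$. For $(j,i)=(1,2)$, use the identity
$$\partial_v(\ell_1\partial_y\ell_2)-\partial_y(\ell_1\partial_v\ell_2)=\pi_1^v\pi_2^v\,\Delta_t' .$$
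Integrate it over $(-\infty,v]\times[-R,R]$. The boundary terms at $y=\pm R$ are at most $e^{2v}m_1m_2(t,\pm R)$ and vanish as $R\to\infty$. Hence $\int\ell_1\partial_y\ell_2\,dy=I_t(v)$. We have shown that
$$\mathbb E\kappa_t^i=0,\qquad \mathbb E[F_i\kappa_t^i]=0,\qquad \mathbb E[F_1\kappa_t^2]=J_t.\tag{3.6}$$
Summation by parts gives
$$\partial_xF_2=\mu_2(S_1-x)+\frac xn=-\sum_t\Big(1-\frac tn\Big)\kappa_t^2,\qquad \frac xn-\Gamma=\sum_t\frac tn(\kappa_t^2-\kappa_t^1).$$
By Fubini's theorem, $V'=2\mathbb E[(F_2-F_1)\partial_xF_2]$. Now (3.4) and (3.5) follow from (3.6). ∎

### 3.2 Upper bound on the flux

For $0\le z\le z_\alpha$, define
$$j(z)=\max_{0\le b\le1}\ \min\Big\{\frac{b(3-z)}2,\ z-b(\alpha-2)\Big\}.$$
This function is continuous, and $0\le j(z)\le(3-z)/2$. The condition $z\le(2\alpha-1)/3$ can be written in the two equivalent forms
$$\frac{3z+1}2\le\alpha,\qquad z+2-\alpha\le\frac{3-z}2.\tag{3.7}$$
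If $z<z_\alpha$, these inequalities are strict and $z<3$. Hence
$$j(z)<\frac{3-z}2\qquad\text{for }z<z_\alpha.\tag{3.8}$$

**Proposition 3.3.** *Assume $(\mathrm H_z)$ for some $0\le z\le z_\alpha$. If $2\le n\le W^z$ and $0<x\le W^3$, then $J\le\Lambda^{C_\alpha}W^{j(z)}$.*

*Proof.* There is nothing to prove if $z=0$. Otherwise fix a level $w\in[\Lambda,W/\Lambda^3]$, and put
$$A=\Lambda^2w,\qquad \tau=\lfloor w^z\rfloor\ge4 .$$
Let $\mathcal G$ be the event that (G1), (G2)$_w$, (2.3) and (3.3) all hold. It holds w.o.p. The *tube* is the set of points with $0<t<n$ and $|y|\le\Lambda\sqrt{nW}$. On $\mathcal G$, every point with $g\le A$ has $|y|\le B$, by (3.3).

Call a site *heavy* if its weight exceeds $w$. Let $Z_i^{-,u}(p)$ be the part of $Z_i^-(p)$ coming from paths that avoid the site $u$. Call a point $p$ *$a$-fresh* if
$$\text{for every heavy site }u\text{ there is }i\in\{1,2\}\text{ with }Z_i^{-,u}(p)\ge e^{-a}Z_i^-(p).$$
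This property depends only on the rows before $p$. Call a time $t$ *critical* if some point $p=(t,y)$ is $A$-fresh and has $g(p)\le A$. Let $\mathcal T$ be the set of critical times.

**Step 1. Only critical times contribute.** We show that on $\mathcal G$,
$$I_t(w)\le e^{-\Lambda}\qquad\text{for }t\notin\mathcal T.\tag{3.9}$$
By (3.1), the points with $g>A$ contribute at most
$$e^{w-A/2}\int e^{(\Lambda-|\Delta_t|)/2}\Delta_t'\,dy\le4e^{w+\Lambda/2-A/2}.$$
Now let $g(p)\le A$. Since $p$ is not $A$-fresh, there is a heavy site $u$ in an earlier row such that
$$(1-e^{-A})Z_i^-(p)\le Z_i^-(u)e^{v_u}Z^W(u;p)\le Z_i^-(p),\qquad i=1,2 .$$
Thus $\Delta_t(y)$ is within $2e^{-A}$ of $\log(m_2(u)/m_1(u))$. By (2.4), $Z^+(u)\ge e^{-\Lambda}Z^W(u;p)Z^+(p)$. Consequently $\mu_1(u)\ge\frac12e^{-\Lambda-A}$, and (2.3) forces $u$ to lie in the tube.

There are at most $W^8$ such sites. The points with $g\le A$ therefore have $\Delta_t'\,dy$-measure at most $4W^8e^{-A}$. The $s$-integral in (3.1) is at most $1+w+\Lambda$, and (3.9) follows.

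**Step 2. There is at most one first bottleneck.** At most one heavy $6A$-fresh site satisfies $\min_i\mu_i(u)>1-\frac12e^{-6A}$. Indeed, two such sites $u,u'$ must lie in different rows, say with $u$ earlier. Then for both $i$,
$$\frac{Z_i^{-,u}(u')}{Z_i^-(u')}=\mu_i(\text{avoid }u\mid\text{visit }u')<e^{-6A},$$
so $u'$ is not $6A$-fresh.

A site of weight $v>g(p)_++7A$ added at a $6A$-fresh point $p$ has all the properties above. The Mecke formula therefore gives
$$\mathbb E\int\mathbf 1_{\{p\text{ is }6A\text{-fresh}\}}\ \nu\big((g(p)_++7A,\,W]\big)\,dp\le1.\tag{3.10}$$

Let $U$ be the set of $6A$-fresh points with $g\le4A$. Let $\mathcal N$ be the number of heavy $6A$-fresh sites in the tube with $\min_i\mu_i(u)\ge e^{-4A}$. We claim that
$$\mathbb E|U|\le\Lambda^{C_\alpha}w^\alpha,\qquad \mathbb E\mathcal N\le\Lambda^{C_\alpha}.\tag{3.11}$$
The first bound follows from (3.10) and (1.2), because $11A\le W/2$.

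For the second, the expected number of sites in the tube with weight above $W/4$ is at most $C\Lambda^2W^{(3z+1)/2-\alpha}\le C\Lambda^2$, by (3.7). Apply the Mecke formula to the other sites. A site of weight $v\le W/4$ added at $p$ is counted only if $p$ is $6A$-fresh and
$$v\ge h:=\max\{w,\ g(p)-4A\}.$$
This forces $h\le W/4$, and then $g(p)_++7A\le h+11A\le\min\{12\Lambda^2h,W/2\}$. By (1.2),
$$\nu([h,\infty))\le\Lambda^{C_\alpha}\nu\big((g(p)_++7A,W]\big).$$
So (3.10) proves (3.11).

**Step 3. Each critical time contributes to $U$ or to $\mathcal N$.** Work on $\mathcal G$. Let $t\le n-\tau-1$ be critical, and let $p=(t,y)$ be an $A$-fresh point with $g(p)\le A$. We show that rows $t+1,\dots,t+\tau$ contain either a site counted by $\mathcal N$ or a subset of $U$ of measure at least $\frac12\tau\sqrt{w\tau}$.

Let $Z^{+,\rm out}(p)$ be the part of $Z^+(p)$ from paths that are outside the tube at some time after $t$. By (2.4) and (2.3),
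$$Z_1^-(p)Z^{+,\rm out}(p)\le e^{\Lambda-\Lambda W}Z_1\le\tfrac12Z_1^-(p)Z^+(p).$$
So the paths that stay in the tube carry at least half of $Z^+(p)$. Cut each of them at its first heavy site in rows $t+1,\dots,t+\tau-1$, or at row $t+\tau$ if there is no such site. There are at most $W^8$ possible cutting sites. Hence some site $u$ in the tube, which is heavy or lies in row $t+\tau$, satisfies
$$Z_B^w(p;u)\,e^{v_u}Z^+(u)\ge e^{-A}Z^+(p).\tag{3.12}$$

Next let $p'$ be a point in a row after $t$, and let $u'$ be any heavy site. Consider the paths to $p'$ that avoid $u'$ before row $t$, use an ordinary site in row $t$, and use no heavy site afterwards. All of them avoid $u'$. By (2.4),
$$Z_i^{-,u'}(p')\ge e^{-\Lambda}Z_i^{-,u'}(p)\,Z^w(p;p'),$$
and the same inequality holds with $Z_i^-$ in place of $Z_i^{-,u'}$. Suppose that a number $Y$ satisfies
$$Z^w(p;p')\,Y\ge e^{-2A}Z^+(p).\tag{3.13}$$
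Since $p$ is $A$-fresh and $g(p)\le A$, we obtain
$$\min_i\frac{Z_i^-(p')Y}{Z_i}\ge e^{-4A},\qquad \max_i\frac{Z_i^{-,u'}(p')Y}{Z_i}\ge e^{-5A}\quad\text{for every heavy }u'.\tag{3.14}$$

If $u$ is heavy, take $p'=u$ and $Y=e^{v_u}Z^+(u)$. Then (3.13) follows from (3.12), and $Z_i^-(u)Y/Z_i=\mu_i(u)\le1$. By (3.14), $u$ is $5A$-fresh and is counted by $\mathcal N$.

Otherwise $u$ lies in row $t+\tau$. Take any $p'\in\mathcal D(p,u)$ and
$$Y=Z^+(p')\ge Z^w(p';u)e^{v_u}Z^+(u).$$
Lemma 2.3 and (3.12) give (3.13). This time $Z_i^-(p')Y/Z_i=m_i(p')\le e^\Lambda$. By (3.14), $p'$ is $6A$-fresh and $g(p')\le4A$. Thus $\mathcal D(p,u)\subset U$, which completes the step.

**Step 4. Summation.** Some residue class modulo $\tau$ contains at least $\#\mathcal T/\tau-1$ critical times $t\le n-\tau-1$. Their ranges of rows in Step 3 are disjoint. Hence, on $\mathcal G$,
$$\#\mathcal T\le\tau+\tau\mathcal N+\frac{2|U|}{\sqrt{w\tau}}.$$
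By (3.11) and (3.7), $\mathbb E[\#\mathcal T;\mathcal G]\le\Lambda^{C_\alpha}w^{\alpha-(1+z)/2}$.

Combine this with (3.2) and (3.9). The contribution of $\mathcal G^c$ is negligible, since $\lambda_t$ has bounded moments. We also have $\sum_t\mathbb EI_t(w)\le Cnw^2$ directly from (3.2). Therefore
$$\bar\nu(w/2)\sum_t\mathbb EI_t(w)\le\Lambda^{C_\alpha}\min\big\{w^{(3-z)/2},\,W^zw^{2-\alpha}\big\}\le\Lambda^{C_\alpha}W^{j(z)}.$$
For $W/\Lambda^3<w\le2W$, the direct bound alone gives $\Lambda^{C_\alpha}W^{z+2-\alpha}$. This is at most $\Lambda^{C_\alpha}W^{j(z)}$, by (3.7) and the choice $b=1$ in $j(z)$.

Finally, $I_t(v)$ is nondecreasing in $v$. With $w_k=2^k\Lambda$,
$$J\le\sum_t\mathbb EI_t(w_0)+\sum_{k\ge1:\,w_k\le2W}\bar\nu(w_k/2)\sum_t\mathbb EI_t(w_k).$$
There are $O(\log W)$ terms, and $1\le\Lambda^{C_\alpha}\bar\nu(w_0/2)$. This proves the proposition. ∎

Since $\varepsilon$ is arbitrary, (3.4), shear invariance and time reversal give the following consequence.

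**Corollary 3.4.** *Assume $(\mathrm H_z)$ with $z\le z_\alpha$. For $n\le W^z$ and $|x-x'|,|y-y'|\le W^3$,*
$$\mathbb E\big[(F^W(0,x;n,y)-F^W(0,x';n,y'))^2\big]\le CW^{j(z)+\varepsilon}\big(|x-x'|+|y-y'|\big).$$

### 3.3 Lower bound on the flux

**Proposition 3.5.** *Assume $(\mathrm H_z)$ with $z<z_\alpha$, and let $3\varepsilon<\alpha-(3z+1)/2$. If $n\le W^z$ and $1<x\le n/2$, then $J\ge\Lambda^{-C_\alpha}$.*

*Proof.* For sites $a<b$ in row $t$, put
$$\varrho_t(a,b)=\mu_1(a)\mu_2(b)-\mu_1(b)\mu_2(a)=\mu_1(a)\mu_2(b)\big(1-e^{\Delta_t(a)-\Delta_t(b)}\big)\ge0 .$$
At time $0$ there is just one pair, with $\varrho_0(0,x)=1$. Let $M_t=\sum_{a<b}\varrho_t(a,b)$, and let $M_t'$ be the part of this sum with $b-a\le1$. Then $M_t$ is the mean of $\operatorname{sgn}(S^2_t-S^1_t)$ under $\mu_1\otimes\mu_2$. Since $\Gamma=\sum_{a<b}(b-a)\varrho_{n-1}(a,b)$, we have
$$M_0=1,\qquad M_0'=0,\qquad M_{n-1}\le M_{n-1}'+\Gamma.\tag{3.15}$$
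Let $\mathcal G'$ be the event that (G1), (2.3) and the sheared version of (2.3) for $\mu_2$ hold. It holds w.o.p., and the tubes of both polymers lie in $[-B,B]$.

**Step 1. The decrease of $M_t$.** The two polymers are Markov chains with the same transition probabilities $P_a(u)$. Hence, for $1\le t\le n-1$,
$$M_{t-1}-M_t=\sum_{a<b}\varrho_{t-1}(a,b)\Big[\sum_uP_a(u)P_b(u)+2\sum_{u<u'}P_a(u')P_b(u)\Big].$$
The bracket is at most $2$. Write $r(u)=P_a(u)P_b(u)$. The Gaussian form of the steps gives
$$P_a(u')P_b(u)=e^{-(b-a)(u'-u)/2}\sqrt{r(u)r(u')}.$$
If $b-a>1$, then (G1) and $2\sqrt{r(u)r(u')}\le r(u)+r(u')$ show that the sites in $[-B,B]$ contribute at most $C\Lambda\sum_ur(u)$ to the bracket. Also,
$$\Delta_t'(u)=\mu_2(S_{t-1}\mid S_t=u)-\mu_1(S_{t-1}\mid S_t=u),$$
so that
$$\sum_{a<b}\varrho_{t-1}(a,b)(b-a)P_a(u)P_b(u)=\mu_1(u)\mu_2(u)\Delta_t'(u).$$
The sites outside $[-B,B]$ are controlled by $\varrho_{t-1}(a,b)\le\mu_1(a)\mu_2(b)$ and confinement. Thus, on $\mathcal G'$,
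$$M_{t-1}-M_t\le2M'_{t-1}+C\Lambda\sum_u\mu_1(u)\mu_2(u)\Delta_t'(u)+4e^{-\Lambda W}.$$
We have $\pi_i^v\le e\,\pi_i^s$ for $s\in[v-1,v]$. By the Mecke formula, the sum over $u$ therefore has expectation at most $e^2J_t$. Summing over $t$, and using (3.15) and $\mathbb E\Gamma\le1/2$, we get
$$\tfrac12-o(1)\le C\Lambda J+2\sum_t\mathbb E[M_t';\mathcal G'].\tag{3.16}$$

**Step 2. Close pairs.** The expected number of sites of weight above $W/8$ in the two tubes is $o(1)$, by the choice of $\varepsilon$. Pairs involving a site of such weight therefore contribute $o(1)$ to the sum in (3.16). For the other pairs, put
$$h(s)=\int_{(-\infty,W/8]}\frac{\nu(dv)}{1+e^{s-v}}\le\min\{1,e^{W/8-s}\}.$$
By the two-point Mecke formula, their contribution to $\mathbb EM_t'$ is at most
$$\mathbb E\iint_{0<b-a\le1}h(g_1(t,a))\,h(g_2(t,b))\int_a^b\Delta_t'(y)\,dy\,da\,db .$$
The function $f=g_i(t,\cdot)+\lambda_t$ is nonnegative and satisfies $f''\le2$. Hence $f'^2\le4f$, and $\sqrt f$ is $1$-Lipschitz. It follows that $g_i(t,a)\ge g_i(t,y)/2-\lambda_t-1$ for $|a-y|\le1$. The last display is thus at most
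$$\mathbb E\int h\big(g(t,y)/2-\lambda_t-1\big)\,\Delta_t'(y)\,dy .$$

We split this expression into three parts, using $g\ge|\Delta_t|-\lambda_t$.

- If $\lambda_t>\Lambda$, the integral is at most $C(W+\lambda_t)$. By Lemma 3.1, this contribution is smaller than any power of $1/W$.
- If $\lambda_t\le\Lambda$ and $g>W/3$, the value of $h$ is at most $e^{-W/48+3\Lambda-|\Delta_t|/16}$. This contribution is also smaller than any power of $1/W$.
- If $\lambda_t\le\Lambda$ and $g\le W/3$, the value of $h$ is at most $\Lambda^{C_\alpha}(1+g_+)^{-\alpha}$. For $g\le16\Lambda$ this follows from $h\le1$. For larger $g$, the value is at most $\bar\nu(g/8)+e^{-g/4}$.

In the third case, (1.2) also gives
$$\int_{(-\infty,W]}\nu(dv)\int_{-\infty}^v\pi_1^s\pi_2^s\,ds\ge\tfrac14\nu((1+g_+,W])\ge\frac{(1+g_+)^{-\alpha}}{8\Lambda}.$$
Hence $\sum_t\mathbb E[M_t';\mathcal G']\le\Lambda^{C_\alpha}J+o(1)$, and (3.16) completes the proof. ∎

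## 4 Proof of Theorem 1.1

### 4.1 Induction on the time scale

For $0\le z<z_\alpha$, put
$$\gamma=\frac12\Big(\frac{3-z}2-j(z)\Big),\qquad \delta=\delta(z)=\min\Big\{\frac\gamma7,\ \frac{\alpha-2}{\alpha+4},\ \frac{z_\alpha-z}2\Big\},\qquad R=W^{(1+z)/2+2\delta}.$$
By (3.8), $\delta$ is positive and continuous on $[0,z_\alpha)$. Also $\delta\le3/28$. In this subsection we take $\varepsilon\le\delta$.

**Lemma 4.1.** *Assume $(\mathrm H_z)$ with $z<z_\alpha$. For every integer $m\in[W^z/8,W^z]$ there is a number $b_m$, with $|b_m-c_m^W|\le2\Lambda W$, such that*
$$\mathbb Q\Big(\sup_{|x|,|y|\le R}|F^W(0,x;m,y)-b_m|>3W^{1-\delta}\Big)\le CW^{-2\delta}.$$

*Proof.* Write $F(x,y)=F^W(0,x;m,y)$, and first fix $y$. There are $O(R2^{-l})$ dyadic intervals of length $2^l\le 8R$ that meet $[-R-3,R+3]$. By Corollary 3.4, the largest increment of $F(\cdot,y)$ over these intervals has second moment at most $CW^{j(z)+\delta}R$. Summing over the $O(\log W)$ values of $l\ge0$, and using Lemma 2.1(b), gives
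$$\Big\|\sup_{|x|\le R}|F(x,y)-F(-R,y)|\Big\|_2\le CW^{1-\gamma+2\delta}\le CW^{1-5\delta}.$$
The same estimate holds with the two variables exchanged.

Divide the range $[-R,R]$ of $y$ into $\lceil W^{6\delta}\rceil$ equal intervals. Taking the maximum over their endpoints multiplies the bound above by at most $CW^{3\delta}$. By Lemma 2.1(d), the function
$$y\longmapsto F(x,y)-F(-R,y)+(x+R)y/m$$
is nondecreasing. Passing from the endpoints to all $y$ therefore costs at most $4R^2W^{-6\delta}/m\le32W^{1-2\delta}$. So the oscillation of $F$ on $[-R,R]^2$ has $L^2$ norm at most $CW^{1-2\delta}$. It exceeds $W^{1-\delta}$ with probability at most $CW^{-2\delta}$.

It remains to locate one value of $F$. Let $X$ and $X'$ be the versions of $F(-R/2,-R/2)$ and $F(R/2,R/2)$ in which the paths stay within $\Lambda\sqrt{mW}<R/2$ of their starting position. These variables are independent and identically distributed. By (2.3), they are w.o.p. within $1$ of the unrestricted values. Hence, with probability at least $1-CW^{-2\delta}$, both are finite and $|X-X'|\le W^{1-\delta}+2$.

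By Fubini's theorem, $X'$ can be replaced in this statement by a deterministic number $b_m$. This proves the probability bound. The bound on $|b_m-c_m^W|$ follows because $|F(0,0)-c_m^W|\le\Lambda W$ w.o.p. ∎

**Proposition 4.2.** *The statement $(\mathrm H_z)$ holds for every $z<z_\alpha$.*

*Proof.* It suffices to prove that $(\mathrm H_z)$ implies $(\mathrm H_{z+\delta(z)})$. Indeed, the sequence $z_0=0$, $z_{l+1}=z_l+\delta(z_l)$ increases to $z_\alpha$.

Let $W^z<n\le W^{z+\delta}$. Divide $[0,n]$ into $k=\lceil n/\lfloor W^z\rfloor\rceil\le3W^\delta$ blocks $[t_{l-1},t_l]$ of nearly equal lengths $m_l\in[W^z/8,W^z]$. Call block $l$ *good* if

- $|F^W(t_{l-1},x;t_l,y)-b_{m_l}|\le3W^{1-\delta}$ for all $|x|,|y|\le R$, and
- row $t_l$ has no site in $[-R,R]$ of weight above $W^{1-\delta}$.

Since $z<3$ and $\delta\le(\alpha-2)/(\alpha+4)$, we have $2R\bar\nu(W^{1-\delta})\le W^{-2\delta}$. So each block is bad with probability at most $CW^{-2\delta}$, independently of the others. The probability that at least $r$ blocks are bad is at most $(CW^{-\delta})^r$.

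Thus w.o.p. at most $\Lambda$ blocks are bad, (G1) and (G2)$_W$ hold, and $\mu(\max|S_t|>B)\le1/2$. Work on this event, and put $b=\sum_lb_{m_l}$.

Decompose the paths that stay in $[-B,B]$ according to their sites $y_1,\dots,y_{k-1}$ in rows $t_1,\dots,t_{k-1}$, with $y_0=y_k=0$. There are at most $W^{8k}\le e^W$ choices. Each contributes at most
$$\prod_{l=1}^k\rho_{m_l}(y_l-y_{l-1})\,e^{F^W(t_{l-1},y_{l-1};t_l,y_l)}\ \prod_{l=1}^{k-1}e^{v_{(t_l,y_l)}}.\tag{4.1}$$
If all $|y_l|\le R$, the logarithm of (4.1) is at most $b+4kW^{1-\delta}+4\Lambda^2W$. Otherwise,
$$\sum_l\frac{(y_l-y_{l-1})^2}{2m_l}\ge\frac{R^2}{2n}\ge\tfrac12W^{1+3\delta},$$
and the logarithm is at most $b+4k\Lambda W-\frac12W^{1+3\delta}\le b$.

For a lower bound, choose each $y_l$ to be an ordinary site within $\Lambda^{1/4}$ of $0$. Then $Z_n^W$ is at least (4.1), whose logarithm is at least $b-3kW^{1-\delta}-3\Lambda^2W-k\Lambda$.

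Hence $|\log Z_n^W-b|\le C\Lambda^2W$ w.o.p. Lemma 2.1(e) controls all moments on the exceptional event. Since $\varepsilon$ is arbitrary, $(\mathrm H_{z+\delta})$ follows. ∎

### 4.2 The upper bound

Letting $W\to\infty$ in Proposition 2.4 shows that $Z_N<\infty$ almost surely. Let $Z_N'$ be an independent copy of $Z_N$.

Fix $0<z<z_\alpha$. Choose $\varepsilon$ so small that $\alpha':=\alpha-\frac12-2\varepsilon$ exceeds both $3z/2$ and $q(1+\varepsilon)$, and put $\kappa=\alpha'/z-3/2>0$. Take $W=rN^{1/z}$ with $r\ge1$. The exceptional event of Proposition 2.4 then has probability at most
$$CN^{-\kappa}r^{-\alpha'}.\tag{4.2}$$
Together with $(\mathrm H_z)$, this gives
$$\mathbb Q\big(|\log Z_N-\mathbb E\log Z_N^W|>2W^{1+\varepsilon}\big)\le CN^{-\kappa}r^{-\alpha'}.\tag{4.3}$$
Apply (4.3) to both copies and integrate in $r$. We obtain
$$\|\log Z_N-\log Z_N'\|_q\le CN^{(1+\varepsilon)/z}.$$
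In particular $\log Z_N\in L^q$ for large $N$, and by Jensen's inequality its centered norm obeys the same bound. Let $\varepsilon\downarrow0$ and $z\uparrow z_\alpha$.

### 4.3 The lower bound

We have $\mathbb E|\log Z_N-\log Z_N'|\le2\|\log Z_N-\mathbb E\log Z_N\|_q$. The following proposition therefore completes the proof of Theorem 1.1.

**Proposition 4.3.** *For every $\eta>0$ and all large $N$,*
$$\mathbb Q\big(|\log Z_N-\log Z_N'|\ge N^{\chi-\eta}\big)\ge N^{-\eta}.$$

*Proof.* Take $W=N^{1/z}\ge N^\chi$. We choose $z<z_\alpha$ close to $z_\alpha$, and then $\varepsilon$ small.

**The regime $2<\alpha\le5$.** Let $E$ be the event that the parallelogram $\mathcal D((0,0),(N,0))$, formed with $w=W$, contains a site of weight above $3\Lambda^2W$. The number of such sites is Poisson with mean at least
$$\tfrac12N^{3/2}W^{1/2}\bar\nu(3\Lambda^2W)=N^{3/2-(\alpha-1/2+2\alpha\varepsilon)/z+o(1)}.$$
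The exponent tends to $0$ as $z\uparrow(2\alpha-1)/3$ and $\varepsilon\downarrow0$. We can therefore arrange that $\mathbb Q(E)\ge N^{-\eta/2}$.

Suppose that $E$ occurs, together with the events of overwhelming probability used in Lemmas 2.2 and 2.3. The paths through the large site then give
$$Z_N\ge e^{3\Lambda^2W}e^{-\Lambda^2W}\cdot\tfrac12Z_N^W,\qquad\text{hence}\qquad\log Z_N\ge\mathbb E\log Z_N^W+\Lambda^2W .$$
By (4.3), $\log Z_N'\le\mathbb E\log Z_N^W+2\Lambda W$ with probability at least $1/2$. Independence gives the claim.

**The regime $\alpha>5$.** We may assume that $\eta<(\alpha-5)/4$. Take $n=N$ in Section 3. Since $\Gamma\ge0$, the relations (3.5), $(\mathrm H_z)$ and (2.2) give
$$\sum_t\frac tNJ_t\le\mathbb E\big[|F_1-c_N^W|\,\Gamma\big]\le\frac{\Lambda Wx}N+W^{-1}\qquad(x\le N).$$
Fix $C_\alpha$ as in Proposition 3.5, and put $X=N/(W\Lambda^{C_\alpha+2})$. For small $\varepsilon$ we have $X\to\infty$, and (3.4) gives $V'(x)\ge\Lambda^{-C_\alpha}$ for a.e. $x\in(1,X]$. Consequently,
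$$4\operatorname{Var}F_N^W\ge V(X)\ge(X-1)\Lambda^{-C_\alpha}.$$
Let $D$ be the difference of the values of $F_N^W$ in the two independent environments. For $z$ close to $3$ and $\varepsilon$ small, this bound and $(\mathrm H_z)$ give
$$\mathbb ED^2\ge N^{2/3-\eta/10},\qquad \|D\|_4\le N^{1/3+\eta/10}.$$
By the Paley–Zygmund inequality, $D^2\ge\frac12N^{2/3-\eta/10}$ with probability at least $\frac14N^{-3\eta/5}$.

By Proposition 2.4, $D$ differs from $\log Z_N-\log Z_N'$ by at most $1$, except with probability $CN^{-(\alpha-5-2\varepsilon)/3}$. For small $\varepsilon$ this is $o(N^{-\eta})$, and the claim follows. ∎

## 5 Proof of Theorem 1.2

For the upper bound, take $W=rN^{1/z}$ as in Section 4.2. By Proposition 2.4 and (4.2),
$$\mathbb E\,\mathbb P^\omega_{N,\beta}\Big(\max_t|S_t|>r^{1/2+\varepsilon}N^{1/2+(1/2+\varepsilon)/z}\Big)\le Cr^{-\alpha'}\qquad(r\ge1).$$
If $q<2\alpha-1$, then $q(\frac12+\varepsilon)<\alpha'$ for small $\varepsilon$. Integrate in $r$, and then let $\varepsilon\downarrow0$ and $z\uparrow z_\alpha$.

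For the lower bound we compare polymers in disjoint strips, as in the proofs of the relation $\chi=2\zeta-1$ in [Ch13, AD13]. It suffices to treat $q=1$. Suppose that for some $\sigma>0$ and infinitely many $N$,
$$\mathbb E\,\mathbb E^\omega_{N,\beta}\max_t|S_t|\le N^{\zeta-2\sigma}.$$
Put $x=N^{\zeta-\sigma}$ and $\tilde Z_N=Z(0,x;N,x)$. Restrict the paths in $Z_N$ and in $\tilde Z_N$ to stay at distance less than $x/2$ from their starting position. The two restricted partition functions are independent and identically distributed. By Markov's inequality, each is at least half of the unrestricted one, except with probability $4N^{-\sigma}$. The same is true for $Z_N'$. Proposition 4.3 therefore implies, for every small $\eta>0$ and large $N$ in our sequence,
$$\mathbb Q\big(|\log Z_N-\log\tilde Z_N|\ge N^{\chi-\eta}-2\big)\ge N^{-\eta}-16N^{-\sigma}.\tag{5.1}$$

Now take $W=N^{1/z}$. By (4.2), Corollary 3.4 and Chebyshev's inequality, the left side of (5.1) is at most
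$$CN^{-\kappa}+CW^{(3-z)/2+\varepsilon}N^{\zeta-\sigma-2\chi+2\eta}.$$
As $z\uparrow z_\alpha$,
$$\frac{3-z}{2z}+\zeta\longrightarrow\frac{3\chi-1}2+\frac{1+\chi}2=2\chi .$$
We can thus fix $z$ and $\varepsilon$, independently of $\eta$, so that this bound is at most $CN^{-\kappa}+CN^{-\sigma/2+2\eta}$ with $\kappa>0$. For $\eta<\min\{\kappa,\sigma/6,\chi\}$, this contradicts (5.1). ∎

## Appendix A. Proof of Lemma 2.1

We have
$$\exp F^W(s,x;t,y)=\sum_S\mathsf b(S)\exp\Big\{\sum_{s<i<t}v_{(i,S_i)}\Big\},\tag{A.1}$$
where $\mathsf b$ is the density of the Gaussian random walk bridge and the sum is over paths using weights at most $W$.

(a) The symmetries of $\mathbb Q$ are immediate. The density $\mathsf b$ is unchanged when the same affine function of time is added to the path and to its endpoints.

(e) Taking expectations in (A.1) gives $\mathbb E\exp F_n^W\le e^{nW}$, which controls the upper tail. Let $d_i$ be the distance from $0$ to the nearest ordinary site of row $i$. It is exponentially distributed. The path through these sites gives $F_n^W\ge-Cn-2\sum_id_i^2$, which controls the lower tail.

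(b) For $t-s=1$ we have $F^W=0$. For $t-s\ge2$, the function $e^{(x^2+y^2)/2}Z^W(s,x;t,y)$ is a sum of terms $e^{xS_{s+1}+yS_{t-1}}$ with positive coefficients. By (a) and (e), it is almost surely finite at all integer points. It is therefore finite, smooth and log-convex everywhere.

It follows that, for any $\mathbf x\in\mathbb R^2$, the function $G(\mathbf x')=F^W(\mathbf x')-c+|\mathbf x'-\mathbf x|^2/2$ is convex. On each lattice square it is bounded above by its largest value at the corners. If $\mathbf x_0$ is an integer point nearest to $\mathbf x$, then also $G(\mathbf x)\ge2G(\mathbf x_0)-G(2\mathbf x_0-\mathbf x)$. These two facts give the stated bound. The proof in one variable is the same.

(c) As in (b), each of the two factors becomes log-convex in $y$ after multiplication by $e^{y^2/2}$, with or without restrictions on the paths. So their product is admissible. If $\phi$ is admissible and nonzero, then $a\mapsto\log\phi(a)+(a-y)^2$ is convex. Hence
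$$\max\{\phi(a),\phi(b)\}\ge e^{-d^2}\phi(y)\qquad\text{for }y-d\le a\le y\le b\le y+d.$$
This gives (2.1). Taking $a=y-d$ and $b=y+d$, and integrating over $d\in[0,1]$, gives the integral bound.

(d) The kernel $\rho_1(y-x)$ has nonnegative $2\times2$ minors. By the Cauchy–Binet formula, this property is preserved under composition against a positive measure.

(f) Let $\Sigma$ be the covariance matrix of the bridge from $(0,0)$ to $(n,0)$. Then $\Sigma_{tt}\le n/4$ and
$$e^{\theta S_t}\,\mathsf b(S)=e^{\theta^2\Sigma_{tt}/2}\,\mathsf b(S-\theta\Sigma_{t\cdot}).$$
Insert this in (A.1). The claim follows with $\tilde F$ equal to $F_n^W$ computed after translating row $i$ by $-\theta\Sigma_{ti}$. By (a), this variable has the law of $F_n^W$. ∎
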